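\documentclass[notitlepage,10pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\def\sech{\operatorname{sech}}
\def\dist{\operatorname{dist}}
\def\Per{\operatorname{Per}}
\def\dv{\operatorname{div}}
\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\LL{{\mathfrak L}}
\def\FF{{\mathfrak F}}
\def\GG{{\mathfrak G}}
\def\DD{{\mathfrak D}}
\def\AAA{{\mathfrak A}}
\def\E{{\mathcal E}}
\def\K{{\mathcal K}}
\def\C{{\mathcal C}}
\def\Proof{\noindent\textit{Proof. }}
\def\qed{$~\square$\goodbreak\medskip}
\def\step#1{\smallskip\noindent\textbf{#1}}

\title{Closed surfaces with prescribed mean curvature\\ and prescribed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $H$ be a smooth positive function on $\R^3$ which lies in $L^3$ or satisfies $\limsup_{|x|\to\infty}|x|H(x)<1$. We prove that $H$ is the mean curvature of closed, immersed, non-embedded surfaces of every sufficiently large genus, none of them multiply covered, if and only if some closed embedded surface has mean curvature everywhere less than $H$. Under the strict form of the conditions of Bakelman--Kantor and Treibergs--Wei, we show that every genus occurs infinitely many times. No symmetry, smallness or genericity is assumed. The proof combines a Lyapunov-Schmidt reduction, a variational choice of a large number of catenoidal necks, and an obstacle problem.
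\end{abstract}

\section{Introduction and main results}

This paper deals with Problem 59 in the list of S.T. Yau \cite{Yau}: find reasonable conditions on a function $H\colon\R^3\to\R$ which guarantee the existence of a closed surface of prescribed genus with mean curvature $H$. By an \emph{$H$-surface} we mean a smooth immersion $X$ of a closed, connected, oriented surface into $\R^3$ such that
$$\mathfrak M(X)=H(X).$$
Here $\mathfrak M$ is the mean curvature, equal to $1$ for the unit sphere with its outer normal. Branch points are not allowed. We call $X$ \emph{simple} if it does not factor through a covering of degree greater than one.

For constant $H\neq0$ the only embedded solutions are round spheres \cite{Al}, while immersed ones exist in every genus, by the work of Wente \cite{We} and Kapouleas \cite{K1,K2}. For nonconstant $H$ there are two classical sufficient conditions. The first one yields star-shaped spheres \cite{BK,TW}; see \cite{CMa} for other results in genus zero. The second one was pointed out by Almgren in a comment to Yau's problem. If $H$ is bounded and in $L^3$, and $\Per(E)<2\int_EH$ for some bounded set $E$, then a solution is obtained by minimization, but its genus is unknown. The recent variational theories give either no information on the genus \cite{ZZ,Maz} or an upper bound for it \cite{CZ,SS,GL}.

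Caldiroli and Musso \cite{CM} addressed the case of genus one for radial, almost constant functions $H\sim1+A|x|^{-\gamma}$, by bending unduloids. Their later paper with Iacopetti \cite{CIM} proves non-existence in certain neighborhoods of those reference surfaces, and notes the conflict with \cite{CM}. These works are our starting point, but none of their results is used here.

Our main result gives a necessary and sufficient condition for large genus. It applies to all smooth positive functions in the class suggested by Almgren.

\begin{Theorem}\label{T:main}
Let $H\colon\R^3\to(0,\infty)$ be a smooth function satisfying one of the following:
\begin{itemize}
\item[$(H_1)$] $H\in L^3(\R^3)$;
\item[$(H_2)$] $\limsup_{|x|\to\infty}|x|H(x)<1$.
\end{itemize}
Then these statements are equivalent:
\begin{itemize}
\item[(i)] there is a nonempty, smooth, bounded open set whose boundary has mean curvature less than $H$ at every point;
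\item[(ii)] there is a simple, non-embedded $H$-surface;
\item[(iii)] for every sufficiently large $g$ there is a simple, non-embedded $H$-surface of genus $g$.
\end{itemize}
Under $(H_2)$ the equivalence remains true if ``non-embedded'' is omitted from (iii).
\end{Theorem}

Condition (i) holds, for instance, if $H>1/r$ on some sphere of radius $r$. It also follows from Almgren's inequality (see Section \ref{S:barriers}). If $H\in L^3$ or $|x|H(x)\to0$, the theorem applies to all multiples of $H$ and shows that
$$\lambda_*=\inf_\Omega\,\max_{\partial\Omega}\,\frac{\mathfrak M(\partial\Omega)}{H}$$
is a sharp threshold. For $0<\lambda<\lambda_*$ there is no $\lambda H$-surface at all, and for $\lambda>\lambda_*$ every large genus occurs.

Under the other classical condition we can prescribe any genus.

\begin{Theorem}\label{T:all}
Let $H$ be smooth and positive near the annulus $\{R_1\le|x|\le R_2\}$, where $0<R_1<R_2$. Assume that:
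\begin{itemize}
\item[$(H_3)$] $R_1H>1$ on $\{|x|=R_1\}$ and $R_2H<1$ on $\{|x|=R_2\}$;
\item[$(H_4)$] $H(x)+x\cdot\nabla H(x)<0$ on the annulus.
\end{itemize}
Then for every $g\ge0$ the annulus contains a sequence of simple $H$-surfaces of genus $g$ whose areas tend to infinity.
\end{Theorem}

Embedded surfaces cannot be expected in these statements. Both apply to suitable radially decreasing functions, for which the method of moving planes leaves only round spheres. We do not treat sign-changing $H$, and we do not estimate the genus from which (iii) holds.

Both theorems rest on a local result. A closed, connected, embedded surface $\Sigma$ with normal $\nu$ and mean curvature $tH$ is called \emph{nondegenerate} if its Jacobi operator
$$\LL=-\Delta-|A_\Sigma|^2-2t\,\partial_\nu H$$
is invertible.

\begin{Theorem}\label{T:gluing}
Let $\Sigma$ be a nondegenerate surface with mean curvature $tH$, where $H$ is smooth and positive near $\Sigma$.
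\begin{itemize}
\item[(A)] If $t=\frac{P-Q}{P+Q}$ with coprime integers $P>Q\ge1$, then there are simple $H$-surfaces of every sufficiently large genus. They converge to $\Sigma$ with multiplicity $P+Q$.
\item[(B)] If $t=1$ and $\Sigma$ has genus zero, then for every $g\ge0$ there is a sequence of simple $H$-surfaces of genus $g$, with diverging areas, which converges to $\Sigma$ in the Hausdorff distance.
\end{itemize}
\end{Theorem}

Part (B) also covers the radial functions considered in \cite{CM}, with either sign of $A$, when they are smooth and positive. It is enough that some root of $rH(r)=1$ satisfies $2r^2H'(r)\ne k(k+1)-2$ for all integers $k\ge0$.

The idea behind (A) is the following. Take $P$ copies of $\Sigma$ and $Q$ copies with reversed orientation. None of them is close to being an $H$-surface, but their errors add up to zero. We join them by $n$ catenoidal necks of size about $1/n$, which transmit the errors from one copy to another. In (B), a single reversed copy is held in place by about $n$ copies of $\Sigma$.

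As in \cite{CM} and \cite{WY}, the integer $n$ is the parameter of a Lyapunov-Schmidt reduction, and the Lagrange multipliers are removed by a variational argument. The main difficulty is that our error in the expansion of the reduced energy is larger than the cost of a collision between two necks. We overcome it by showing that this error hardly changes when a neck is moved. For Theorem \ref{T:main}, nondegeneracy is obtained by minimizing outside the barrier for almost every $t<1$.

Our construction is related to the doubling of minimal surfaces introduced by Kapouleas. The use of Green's functions matched to catenoids comes from that theory, see \cite{KM}. The closest work is by Chu and Stern \cite{CS}. They double minimal surfaces of index one, for generic metrics, by means of a Coulomb energy, and they suggest looking for similar methods for stackings. Our function $W$ below is an analogue of their energy. For doublings with constant mean curvature, and for stackings, in symmetric settings, see \cite{Ri,BP,Wi}. The separation estimate in Lemma \ref{L:good} follows an argument for Coulomb gases due to Lieb (see \cite{RS}), and Lemma \ref{L:springs} uses Agmon's exponential weights.

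The paper is organized as follows. In Section \ref{S:necks} we select the admissible configurations of necks, and in Section \ref{S:reference} we build the reference surfaces. Sections \ref{S:linear} and \ref{S:reduced} contain the linear theory and the reduction. Theorem \ref{T:gluing} is proved in Section \ref{S:variational}, and Theorems \ref{T:main} and \ref{T:all} in Section \ref{S:barriers}.

\section{Preliminaries on configurations of necks}\label{S:necks}

Until the end of Section \ref{S:variational} we work under the assumptions of Theorem \ref{T:gluing}. The number $n$ of necks is large, and
$$\eps=1/n,\qquad\ell=\eps^{1/2}.$$
Positive constants $c,C$ do not depend on $n$ or on the configuration. We write $A\lesssim B$ if $A\le C(\log n)^CB$, and $O(B)$ denotes a quantity whose modulus is $\lesssim B$. Thus \emph{powers of $\log n$ are absorbed in the symbols $\lesssim$ and $O$}, but not in $c$ and $C$.

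A \emph{sheet} is a copy of $\Sigma$ oriented by $\sigma\nu$, where $\sigma=\pm1$. Every neck joins an \emph{upper} sheet ($\sigma=1$) to a \emph{lower} sheet ($\sigma=-1$). There are $d$ \emph{main} sheets, with signs $\sigma_i$, and we define $m\colon\Sigma\to\R^d$ by $m_i=2(\sigma_i-t)H$.

\step{Case A.} There are $P$ upper and $Q$ lower sheets, all of them main, so that $d=P+Q$ and $\sum\sigma_i=td$. Divide $[0,1]$ into $P$ equal intervals $I_i$, indexed by the upper sheets, and into $Q$ equal intervals $I'_j$, indexed by the lower ones. A \emph{type} is a pair $e=(i,j)$ such that $h_e:=\frac{4PQ}{d}|I_i\cap I'_j|>0$. A neck of this type joins the sheets $i$ and $j$, and we set $v_e=\mathbf e_i-\mathbf e_j\in\R^d$. Since $P$ and $Q$ are coprime, there are $d-1$ types and they connect all the sheets. Hence the $v_e$ form a basis of $V=\{\xi\in\R^d:\sum\xi_i=0\}$.

\step{Case B.} There is one lower sheet, which is the only main sheet, and there are $n-g$ upper sheets, called \emph{leaves}. The first $2g$ necks are called \emph{special}. They are grouped in pairs $\{a,a^*\}$, and each pair is attached to one leaf. Every other neck has a leaf of its own. There is only one type, with $v_e=-1\in V=\R$ and $h_e=4$.

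\smallskip
In both cases
\begin{equation}\label{types}
m=H\sum_eh_ev_e,\qquad v_e\cdot v_{e'}\ge0,\qquad1\le|v_e|^2\le2 .
\end{equation}
Terms containing $a^*$ are understood to be absent when $a$ is not special.

Set $\LL_0=-\Delta+1$ on $\Sigma$ and define $G$ by $\LL_0G(\cdot,p)=2\pi\delta_p$. Then $G\ge c$. In normal coordinates $y$ at $p$, with $r=|y|$, the function $G(\cdot,p)+\log r$ is the sum of a constant $R(p)$, a linear function, and a remainder whose $j$-th derivatives are bounded by $C_jr^{2-j}|\log r|$. In Case B we define $G^*$ and $R^*$ in the same way for $\LL$; then $G^*\ge-C$. We put $R_0=R$ in Case A and $R_0=(R+R^*)/2$ in Case B.

We need a truncation of $G$. Fix a smooth concave function $\Phi$ with $\Phi(s)=s$ for $s\le-1$ and $\Phi(s)=0$ for $s\ge1$. For small $r>0$ let $L_r=\log(1/r)+C_0$, with $C_0$ large and fixed, and set
$$G_{p,r}=L_r+\Phi(G(\cdot,p)-L_r),\qquad K_{p,r}=G(\cdot,p)-G_{p,r},\qquad\vartheta_{p,r}=\LL_0G_{p,r}.$$
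By concavity $K_{p,r}$ and $\vartheta_{p,r}$ are nonnegative, and both are supported in $B_r(p)$. Moreover $|K_{p,r}-\log^+(r/\dist(\cdot,p))|\le C$ and $|\nabla^j\vartheta_{p,r}|\le C_jr^{-2-j}$. We shall often use the identity
\begin{equation}\label{mean}
2\pi f(p)=\int_\Sigma f\,\vartheta_{p,r}+\int_\Sigma K_{p,r}\,\LL_0f ,
\end{equation}
in which $f$ may have logarithmic poles away from $p$. In particular $2\pi-Cr^2\le\int\vartheta_{p,r}\le2\pi$.

A \emph{configuration} $p$ is a list of $n$ entries $(p_a,e_a)$, each made of a point of $\Sigma$ and a type. We write $v_a=v_{e_a}$. Given neck-sizes $\rho\in[0,\rho_*]^n$, where $\rho_*$ is a small constant, the heights of the main sheets are the components of
$$u=u^0-\sum_a\rho_av_aG(\cdot,p_a),\qquad u^0=\LL_0^{-1}m .$$
The height of a leaf is $-\sum\rho_aG^*(\cdot,p_a)$, the sum running over its necks. Set
\begin{gather*}
S(s,x)=s^2\Big(\log\frac2s+\frac12+R_0(x)\Big),\\
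W(p,\rho)=\sum_a\big[\rho_av_a\cdot u^0(p_a)-S(\rho_a,p_a)\big]-\sum_{a<b}\rho_a\rho_b(v_a\cdot v_b)G(p_a,p_b)-\sum_{a<a^*}\rho_a\rho_{a^*}G^*(p_a,p_{a^*}),
\end{gather*}
with the convention $0\cdot\infty=0$. This function is upper semicontinuous. For fixed $\rho$ it is continuous in $p$, with values in $[-\infty,\infty)$. Hence $W(p):=\max_\rho W(p,\rho)$ is finite and continuous.

A \emph{move} is an arbitrary change of one entry of $p$. Let $D(p)\ge0$ be the largest increase of $W(p)$ produced by a move. Then $D$ is continuous, and the set
$$\K=\{p:D(p)\le\eps^2\}$$
contains the maximum points of $W$.

\begin{Lemma}\label{L:good}
There is a small constant $c_0$ such that, with $\ell_0=c_0\ell$, the following holds whenever $p\in\K$ and $\rho$ maximizes $W(p,\cdot)$.
\begin{itemize}
\item[(i)] $c\eps\le\rho_a\le C\eps$ for all $a$.
\item[(ii)] $\dist(p_a,p_b)\ge10\ell_0$ if $a\ne b$ and $v_a\cdot v_b\ne0$, that is, if the two necks have a sheet in common.
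\item[(iii)] Let $K_a=K_{p_a,\ell_0}$, $\vartheta_a=\vartheta_{p_a,\ell_0}$ and $\bar u=u+\sum\rho_av_aK_a$. Then $|\nabla^j\bar u|\lesssim\eps\ell^{-j}$ for each $j\ge0$.
\item[(iv)] Every disc of radius $C\ell\sqrt{\log n}$ contains points $p_a$ of all types.
\end{itemize}
\end{Lemma}

\Proof
The function
$$U_a(x,e)=v_e\cdot u(x)+\rho_a(v_e\cdot v_a)G(x,p_a)-\rho_{a^*}G^*(x,p_{a^*})$$
does not depend on the $a$-th neck. With $U_a=U_a(p_a,e_a)$, the part of $W$ which involves this neck is $\rho_aU_a-S(\rho_a,p_a)$. If $\rho_a>0$, maximality gives
\begin{equation}\label{match}
U_a\ge2\rho_a\big(\log(2/\rho_a)+R_0(p_a)\big)>0,\quad\text{with equality on the left if }\rho_a<\rho_* .
\end{equation}
Since $p\in\K$, for all $a,x,e$ and $s\in[0,\rho_*]$ we also have
\begin{equation}\label{move}
sU_a(x,e)-S(s,x)\le\rho_aU_a-S(\rho_a,p_a)+\eps^2 .
\end{equation}

\step{Step 1: the neck-sizes.} Put $\bar\rho=\max\rho_a$ and $\mu=\max_e\sup v_e\cdot u$. If $\rho_a>0$, apply (\ref{mean}) at $p_a$, with $r=\sqrt{\rho_a}$, to $f=v_a\cdot u+|v_a|^2\rho_aG(\cdot,p_a)$. We have $\LL_0f\le C$ by (\ref{types}), $f(p_a)\ge U_a-C\bar\rho$, and $\int G(\cdot,p_a)\vartheta_{p_a,r}=2\pi L_r$. Therefore
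\begin{equation}\label{gap}
\sup_{B_{\sqrt{\rho_a}}(p_a)}(v_a\cdot u)^+\ge\rho_a\log(1/\rho_a)-C\bar\rho .
\end{equation}
As $\rho_*$ is small, this gives $\mu^+\ge\frac12\bar\rho\log(1/\bar\rho)$. If $a$ is not special and $\rho_a<\rho_*$, then $U_a(x,e)\ge v_e\cdot u(x)$, and (\ref{match})--(\ref{move}) yield
\begin{equation}\label{move2}
s\mu-2s^2\log(1/s)\le3\rho_a^2\log(1/\rho_a)+\eps^2\qquad\forall s\in(0,\rho_*].
\end{equation}

From (\ref{match}) and $G\ge c$ we see that the sizes of the necks of each type have bounded sum. So some non-special neck has $\rho_a\le C\eps$. Using it in (\ref{move2}) with $s=\eps$, we get $\mu\le C\eps\log n$, and hence $\bar\rho\le C\eps$. Next,
$$2\pi\sum_a\rho_a\,v_e\cdot v_a=\int v_e\cdot m-\int v_e\cdot u\ge c .$$
Thus $\bar\rho\ge c\eps$ and $\mu\ge c\eps\log n$. Now (\ref{move2}), with $s$ a small multiple of $\eps$, proves (i) for all non-special necks.

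\step{Step 2: separation.} Suppose $\rho_a\ge c\eps$. Taking $s=\rho_a$ in (\ref{move}) we find $U_a(\cdot,e_a)\le U_a+C\eps$ on $\Sigma$. Apply (\ref{mean}) to this function at $p_a$, with $r=\ell$. We obtain
$$2\pi U_a\le2\pi U_a+C\eps-2\pi\sum_{b\ne a}\rho_b(v_a\cdot v_b)K_{p_a,\ell}(p_b).$$
Hence $K_{p_a,\ell}(p_b)\le C$, that is $\dist(p_a,p_b)\ge c\ell$, whenever $\rho_b\ge c\eps$ and $v_a\cdot v_b\ne0$.

In Case B it follows that some non-special point lies at distance at least $c$ from all the special ones. By (\ref{gap}), there is $x$ near it such that $U_a(x,e)\ge c\eps\log n$ for every special $a$. Then (\ref{move}) gives $\rho_a\ge c\eps$ as before. This completes the proof of (i) and (ii).

\step{Step 3: the heights.} The function $\bar u$ is smooth, takes values in $V$, and solves
\begin{equation}\label{ubar}
\LL_0\bar u=m-\sum_a\rho_av_a\vartheta_a .
\end{equation}
The right-hand side is bounded by $C$. Applying (\ref{mean}) with $r=\ell$ to $v_e\cdot\bar u$, we get $v_e\cdot\bar u\le\mu+C\eps\le C\eps\log n$ everywhere. By (\ref{match}), $v_a\cdot\bar u(p_a)\ge-C\eps\log n$. Harnack's inequality extends this lower bound to $B_{\ell_0}(p_a)$.

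Since the $v_e$ form a basis of $V$, the upper bounds and (\ref{types}) imply $-m\cdot\bar u\ge c|\bar u|-C\eps\log n$. At a maximum point of $|\bar u|$ we thus have
$$0\ge\bar u\cdot\Delta\bar u=|\bar u|^2-m\cdot\bar u+\sum_a\rho_a\vartheta_a\,v_a\cdot\bar u\ge c|\bar u|-C\eps\log n .$$
So $|\bar u|\le C\eps\log n$, and (iii) follows from elliptic estimates at scale $\ell$.

Finally, test (\ref{ubar}) with a standard cut-off function $\eta$ of a disc of radius $r$. The $v_e$ being independent, for every $e$ we find
$$\Big|h_e\int H\eta-\sum_{e_a=e}\rho_a\int\vartheta_a\eta\Big|\le C\eps\log n .$$
The first term is at least $cr^2$, and (iv) follows.
\qed

We take $c_0\le1/10$ so small that the discs $B_{4\ell_0}(p_a)$ do not cover $\Sigma$. For $\xi\colon\Sigma\to\R^d$ set $\langle\xi\rangle_a=\frac1{2\pi}\int v_a\cdot\xi\,\vartheta_a$. By (\ref{mean}) and (\ref{ubar}), the equalities in (\ref{match}) can be written as
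\begin{equation}\label{T}
\langle\bar u\rangle_a=T_a(\rho):=2\rho_a\log\frac2{\rho_a}-\big(|v_a|^2L_{\ell_0}+\kappa_a\big)\rho_a+\rho_{a^*}G^*(p_a,p_{a^*})+\kappa_a',
\end{equation}
where $\kappa_a,\kappa'_a$ depend only on $(p_a,e_a)$ and $|\kappa_a|\le C$.

Call a symmetric $n\times n$ matrix $\tau$ \emph{admissible} if $\tau_{ab}=0$ for $b\notin\{a,a^*\}$ and its eigenvalues lie in $[\frac12\log n,3\log n]$. The matrix $T'(\rho)$ is admissible for $\rho\in[c\eps,C\eps]^n$. Indeed, up to bounded errors, its diagonal entries are $\log n$ in Case A and $\frac32\log n$ in Case B, while $-C\le G^*(p_a,p_{a^*})\le\frac12\log n+C$. For admissible $\tau$ define
$$\AAA\xi=\LL_0\xi+\sum_a\big(\tau^{-1}\langle\xi\rangle\big)_av_a\vartheta_a .$$
This operator is positive and self-adjoint. It preserves $V$-valued functions and equals $\LL_0$ on $V^\perp$-valued ones.

\begin{Lemma}\label{L:springs}
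Let $p\in\K$ and $\AAA\xi=f$, with $f$ bounded and $V$-valued. Then $\|\xi\|_\infty\lesssim\eps\|f\|_\infty$. Moreover, there is $\ell_*\lesssim\ell$ with the following property. If $f$ is supported in a closed set $\Gamma$ containing the special points, then $|\xi|\le\eps^{100}\|f\|_\infty$ at distance at least $\ell_*$ from $\Gamma$.
\end{Lemma}

\Proof
On a disc $B$ as in Lemma \ref{L:good}(iv), with the radius doubled, Poincar\'e's inequality gives $\int_B|v_e\cdot\xi|^2\lesssim\eps\big(\int_B|\nabla\xi|^2+\langle\xi\rangle_a^2\big)$ for a neck $a$ of type $e$ in $B$. Summing over the types and over a covering, we get
$$\|\xi\|_{L^2}^2\lesssim\eps\,(\AAA\xi,\xi)_{L^2}\qquad\text{for every $V$-valued }\xi .$$
Let $\phi=\pm\dist(\cdot,\Gamma)/\ell'$ with $\ell'\ge\ell$, where $\Gamma$ is any closed set containing the special points. The oscillation of $\phi$ on $\operatorname{supp}\vartheta_a\cup\operatorname{supp}\vartheta_{a^*}$ is at most $C\ell/\ell'$. Therefore
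$$\big|(\AAA\xi,e^{2\phi}\xi)_{L^2}-(\AAA(e^\phi\xi),e^\phi\xi)_{L^2}\big|\le C(\ell\ell')^{-1}\|e^\phi\xi\|_{L^2}^2 .$$
If $\ell'/\ell$ is a sufficiently large power of $\log n$, we deduce $\|e^\phi\xi\|_{L^2}\lesssim\eps\|e^\phi f\|_{L^2}$.

For the first claim, take the minus sign and let $\Gamma$ consist of a given point $x$ and the special points. The $L^2$ norm of $\xi$ on the $3\ell$-neighborhood of $\Gamma$ is then $O(\eps\ell)\|f\|_\infty$. Hence $|\LL_0\xi|\lesssim\|f\|_\infty$ on $B_\ell(x)$, and the local estimate gives $|\xi(x)|\lesssim\eps\|f\|_\infty$. The second claim follows in the same way, with the plus sign and $\ell_*=C\ell'\log n$.
\qed

\begin{Lemma}\label{L:local}
For $p\in\K$ the maximizer $\rho$ is unique, and it depends smoothly on $p$ in the interior of $\K$. Let $p,p'\in\K$ differ in at most $k$ entries, $k\ge1$. Then there is a union $\mathcal U$ of $O(k)$ discs of radius $\ell$, containing the changed and the special points, such that
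$$\ell^j|\nabla^j(\bar u-\bar u')|\lesssim\eps^{100}\ \text{ outside }\mathcal U,\qquad|\rho_a-\rho'_a|\lesssim\eps^{100}\ \text{ if }p_a\notin\mathcal U .$$
\end{Lemma}

\Proof
Put $\xi=\bar u-\bar u'$. Let $\tau$ be the average of $T'$ over the segment from $\rho'$ to $\rho$, where $T$ refers to $p$. By (\ref{T}), $\langle\xi\rangle_a=(\tau(\rho-\rho'))_a$ for every unchanged, non-special $a$. By (\ref{ubar}), $\AAA\xi$ is $O(1)$ and is supported within distance $\ell_0$ from the changed and the special points. The estimates follow from Lemma \ref{L:springs} and elliptic regularity.

If $p=p'$, the same computation gives $\AAA\xi=0$, so $\rho=\rho'$. A unique maximizer depends continuously on $p$. Smoothness follows from the implicit function theorem, since the derivative of $T(\rho)-\langle\bar u\rangle$ with respect to $\rho$ is positive definite.
\qed

\section{The reference surfaces}\label{S:reference}

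Fix $p\in\K$. We write the points near $\Sigma$ as $x+z\nu(x)$ and the volume element as $\jmath(x,z)\,dA_\Sigma\,dz$. Functions on $\Sigma$, including $\nu$, are extended so as to be independent of $z$. For an immersion $X$ into this neighborhood, with normal $N$, set
$$\FF(X)=2\big(\mathfrak M(X)-H(X)\big),\qquad\E(X)=\int(1-2\mathcal H\cdot N)\,dA,\qquad\mathcal H=\frac\nu\jmath\int_0^zH\jmath\,dz .$$
Since $\dv\mathcal H=H$, we have $\E'(X)[Y]=\int\FF(X)\,Y\cdot N\,dA$.

Near $p_a$ we use the coordinates $(y,z)$, where $y$ are normal coordinates on $\Sigma$ and $r=|y|$. Let $u_a^\pm$ be the heights of the upper and the lower sheet of the $a$-th neck. By the equality in (\ref{match}) and Lemma \ref{L:good}, for $\rho_a\le r\le4\ell_0$ we have
\begin{equation}\label{expansion}
u_a^\pm=c_a\pm\rho_a\log\frac{2r}{\rho_a}+b_a^\pm\cdot y+q_a^\pm,\qquad|c_a|\lesssim\eps,\quad|b_a^\pm|\lesssim\ell,\quad|\nabla^jq_a^\pm|\lesssim r^{2-j}.
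\end{equation}
Accordingly, with $\omega=(\cos\theta,\sin\theta)$, we consider in these coordinates the catenoid and its normal
$$X_a^0(s,\theta)=(\rho_a\omega\cosh s,\ c_a+\rho_as),\qquad N^0=(-\omega\sech s,\ \tanh s).$$
Its Euclidean Jacobi operator is $\varrho^{-2}\LL_c$, where
$$\varrho=\rho_a\cosh s,\qquad\LL_c=-\partial_{ss}-\partial_{\theta\theta}-2\sech^2s .$$
The kernel of $\LL_c$ contains $\tanh s$, $s\tanh s-1$, $\omega\sech s$ and $\omega J(s)$, with $J(s)=\sinh s+s\sech s$.

The horizontal translations of the necks give rise to Lagrange multipliers. Fix a smooth, compactly supported function $\zeta\ge0$, equal to $1$ on an interval $[0,C]$ which contains all possible values of $\rho_a/\eps$. Set $Z(y)=\eps^{-2}\zeta(r/\eps)\,y$ and $Z_a=Z/\jmath$. On the catenoid,
$$\varrho^2Z=\eps\,\zeta_a(s)\,\omega ,$$
where $\zeta_a\ge0$ belongs to a compact family of even, nonzero, compactly supported functions. We fix $s_0\ge2$ such that they all vanish for $|s|\ge s_0-1$, and we call $\{|s|\le s_0\}$ the \emph{core} of the neck. The function $Z_a$ is only evaluated on the $a$-th core, and is taken to be zero on the rest of the surface.

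Let $J_a$ solve $-J_a''+J_a-2J_a\sech^2s=\beta_a\zeta_a$, with $J_a=J$ for large $s$ and $\beta_a=-2/\int_0^\infty\zeta_a\sech s\,ds$. The Wronskian with $\sech s$ shows that $J_a'(0)=0$, so $J_a$ is even. We add to $J_a$ a bounded multiple of $\sech s$ in order to have $\int J_a\zeta_a\,ds=0$.

Fix a smooth, rotationally symmetric field $\mathbf v(s,\theta)$ with $\mathbf v\cdot N^0=1$, vertical for $|s|\ge1$. Fix also a smooth function $\eta$ equal to $0$ for $s\le0$ and to $1$ for $s\ge1$. Put
$$Y_a=\frac{\rho_a}2\Big[\big(J\,(b_a^++b_a^-)+J_a\,(b_a^+-b_a^-)\big)\cdot\omega\Big]\mathbf v+\big[\eta(s)q_a^++\eta(-s)q_a^-\big]\partial_z .$$
For $\pm s\ge s_0$ the surface $X_a^0+Y_a$ is the graph of $u_a^\pm+\tilde u_a^\pm$, where
\begin{equation}\label{tail}
|\nabla^j\tilde u_a^\pm|\lesssim r^{-j}\big(\eps^3r^{-2}+\eps^2\ell r^{-1}\big).
\end{equation}
We cut off $\tilde u_a^\pm$ in the annulus $\ell_0\le r\le2\ell_0$ and continue each sheet as the graph of its height.

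This defines the reference immersion $X=X_p\colon M\to\R^3$. The surface $M$ is oriented, and it is connected because all types occur. Its genus is
\begin{equation}\label{genus}
d\cdot\operatorname{genus}(\Sigma)+n-d+1\quad\text{in Case A},\qquad g\quad\text{in Case B}.
\end{equation}
The $a$-th \emph{neck} is the annular region $\{r\le4\ell_0\}$ of $M$, with coordinates $(s,\theta)$. On it $|\nabla^j(X-X_a^0)|\lesssim\ell\varrho^{1-j}$.

We extend $\varrho$ smoothly to $M$. Outside the necks we take it comparable to $\ell$ on the main sheets, and comparable to the distance from the poles on each leaf. H\"older norms on $M$, with a fixed exponent $\alpha\in(0,1)$, refer to the induced metric multiplied by $\varrho^{-2}$, which has uniformly bounded geometry. The pointwise estimates for $X$ given below also hold, by the same computations, for the derivatives in this metric. On $\Sigma$ we denote by $C_\ell^{j,\alpha}$ the norms for the metric multiplied by $\ell^{-2}$. Set
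$$\|f\|_0=\eps^{-1}\|\varrho^2f\|_{C^{0,\alpha}(M)},\qquad\|\varphi\|_2=\eps^{-1}\|\varphi\|_{C^{2,\alpha}(M)},\qquad\|w\|_*=\|w\|_{C^1(\Sigma)}+\|\nabla^2w\|_{C_\ell^{0,\alpha}}.$$
Finally, for immersions $\tilde X$ close to $X$ we introduce the constraints
$$\C_a(\tilde X)=\eps^{-2}\int zZ_a\,\nu\cdot\tilde N\,d\tilde A\in\R^2,\qquad\text{so that}\quad\C_a'(\tilde X)[Y]=\eps^{-2}\int Z_a\,Y\cdot\tilde N\,d\tilde A .$$
One may replace $z$ by $z$ minus a constant in $\C_a$. Indeed, the components of $Z_a$ multiplied by $\nu$ are divergence free and have zero flux through the catenoid.

\begin{Lemma}\label{L:error}
Let $\lambda_a^0=\beta_a\rho_a(b_a^+-b_a^-)/(2\eps)$ and $f_p=\FF(X)-\sum\lambda_a^0\cdot Z_a(X)$. Then
$$|\lambda_a^0|\lesssim\ell,\qquad\|f_p\|_0\lesssim\eps,\qquad|\C_a(X)|\lesssim\eps .$$
\end{Lemma}

\Proof
The first bound follows from (\ref{expansion}). For the second one we must show that $f_p=O(\eps^2\varrho^{-2})$.

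On a core this means $f_p=O(1)$. The Jacobi operator applied to the normal component of the first term of $Y_a$ gives exactly $\lambda_a^0\cdot Z$. The second term of $Y_a$ contributes $O(1)$, and the quadratic remainder is $O(\ell^2/\eps)=O(1)$. The function $H$, and the difference between the ambient metric and $|dy|^2+dz^2$, also contribute $O(1)$.

Elsewhere $X$ is the graph of a function $U$ with $|\nabla^jU|\lesssim\eps\varrho^{-j}$, and
\begin{equation}\label{graph}
\sigma\FF(X)=-\dv\frac{\nabla U}{\sqrt{1+|\nabla U|^2}}-2(\sigma-t)H+O\big(|U|+|U||\nabla^2U|+|\nabla U|^2\big).
\end{equation}
On a main sheet, at distance at least $\ell_0$ from the poles, this is $O(\eps)$, because $\LL_0u_i=m_i$ and (\ref{tail}) holds. On the corresponding part of a leaf, the linear part of $\FF$ is $\LL U$, and the nonlinear part is $O(\eps^2\varrho^{-2})$. Since $\LL$ annihilates the height of the leaf, the bound holds there too.

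It remains to consider the region $|s|\ge s_0$, $r\le\ell_0$. Here the error in (\ref{graph}) is $O(\eps^2r^{-2})$, and so is the error made by using the Euclidean metric in $y$. Write $U=U_c+U'$, where $U_c$ describes the catenoid. Then $|\nabla U'|\lesssim\ell$ and $|\nabla^2U'|\lesssim1+\eps^2\ell r^{-3}$. The linearization at $U_c$ annihilates the terms containing $b_a^\pm$, which are Jacobi fields. On $q_a^\pm$ it gives
$$-\Delta q_a^\pm+O(\eps^2r^{-2})=2(\sigma-t)H+O(\eps^2r^{-2}).$$
The remainder is bounded by a multiple of $|\nabla U'|^2(|\nabla^2U_c|+|\nabla^2U'|)+|\nabla U_c||\nabla U'||\nabla^2U'|$, which is $O(\eps^2r^{-2})$.

As for the constraints, $\C_a(X_a^0)=0$ by symmetry. The first term of $Y_a$ does not contribute to first order, because $\int J\zeta_a=\int J_a\zeta_a=0$. The second term contributes $O(\eps)$, and the quadratic remainder is $O(\ell^2)$.
\qed

\section{Study of the linearized problem}\label{S:linear}

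In Case A all the sheets can move together by an amount which is not small compared with the neck-sizes. We describe this displacement by a separate unknown $w\colon\Sigma\to\R$. In Case B we always take $w=0$. For $\psi=(w,\varphi,\lambda)$, with $\varphi\colon M\to\R$ and $\lambda\in(\R^2)^n$, set
$$X_\psi=X+w(X)\nu(X)+\varphi N,\qquad\GG(\psi)=\Big(\FF(X_\psi)-\sum_a(\lambda_a^0+\lambda_a)\cdot Z_a(X_\psi),\ \big(\C_a(X_\psi)\big)_a\Big).$$
We use the norms $\|\psi\|=\|w\|_*+\|\varphi\|_2+\max|\lambda_a|$ and $\|(f,\gamma)\|=\|f\|_0+\max|\gamma_a|$.

\begin{Lemma}\label{L:smooth}
On the ball $\|\psi\|\le\ell$, the derivatives of $\GG$ up to order three have norm $O(1)$.
\end{Lemma}

\Proof
The field $Y=X_\psi-X$ satisfies $|Y|+|\nabla Y|\lesssim\|\psi\|$ and $|\nabla^2Y|\lesssim\eps\varrho^{-2}\|\psi\|$, together with the corresponding H\"older bounds. The mean curvature is smooth in the first derivatives of the immersion and linear in the second ones. On the necks and the main sheets $1+|\nabla^2X|\lesssim\eps\varrho^{-2}$, which gives the claim for $\FF$. On the leaves we only have $|\nabla^2X|\lesssim1+\eps\varrho^{-2}$, but this is enough because there $|Y|+\varrho|\nabla Y|\lesssim\eps\|\psi\|$.

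On a core, use the coordinates $y/\eps$ and $(z-c_a-w(p_a))/\eps$. The displacement $w\nu$ does not change $y$, and $w-w(p_a)=O(\eps)\|w\|_*$. So in these coordinates the derivatives of $X_\psi$ with respect to $\psi$ are $O(1)$. This gives the claim for $Z_a$ and $\C_a$.
\qed

The goal of this section is the following result.

\begin{Theorem}\label{T:linear}
For $p\in\K$ the operator $\DD=\GG'(0)$ has a right inverse $\mathfrak R$ of norm $O(1)$.
\end{Theorem}

We first solve the problem on a single neck.

\begin{Lemma}\label{L:neck}
On the $a$-th neck, the problem
$$\LL_c\varphi=f+\zeta_a\,\lambda\cdot\omega,\qquad\int\varphi\,\zeta_a\,\omega\,ds\,d\theta=\gamma,\qquad\varphi=0\ \text{ on the boundary},$$
has a unique solution $(\varphi,\lambda)$, and $\|\varphi\|_{C^{2,\alpha}}+|\lambda|\lesssim\|f\|_{C^{0,\alpha}}+|\gamma|$.
\end{Lemma}

\Proof
The length of the cylinder is comparable to $\log n$. By Schauder theory it is therefore enough to prove $L^2$ bounds, and we separate the Fourier modes in $\theta$.

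On the modes of order at least two, $\LL_c\ge2$. On the mode zero, variation of constants with the solutions $\tanh s$ and $s\tanh s-1$ gives a unique solution, with a bound polynomial in the length. On the modes of order one the operator is $-\partial_{ss}+1-2\sech^2s$. On the line it is nonnegative, with an isolated zero eigenvalue and eigenfunction $\sech s$. Since $\int\zeta_a\sech s\ge c$, it is uniformly coercive on the functions orthogonal to $\zeta_a$. The solution is then found by constrained minimization, and $\lambda$ is estimated by testing with $\zeta_a\omega$.
\qed

\noindent\emph{Proof of Theorem \ref{T:linear}.}
We construct a linear map of norm $O(1)$ which solves $\DD\psi=(f,\gamma)$ up to an error $O(\eps^{1/4})\|(f,\gamma)\|$. A Neumann series then gives $\mathfrak R$.

Recall that $\FF'(X)[\varphi N]=\LL_X\varphi$, with $\LL_X=-\Delta_X-|A_X|^2-2\partial_NH$. Put $r_1=\eps^{3/4}$. Up to operators whose coefficients are $O(\ell)$ in the rescaled metric, $\varrho^2\LL_X$ equals
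\begin{equation}\label{models}
\begin{gathered}
\LL_c\ \text{ on the necks},\\
\varrho^2\LL_0\ \text{ on the main sheets and }\ \varrho^2\LL\ \text{ on the leaves, where }\varrho\ge r_1 .
\end{gathered}
\end{equation}
Likewise, $Z_a(X)$ and $\C_a'(X)[\varphi N]$ may be computed on the catenoid with relative error $O(\ell)$. The term of $\DD$ containing $\lambda^0$ has norm $O(\ell)$.

\step{Step 1: the necks.} By Lemma \ref{L:neck} we solve on each neck
$$\LL_c\varphi_a=\varrho^2(f+\lambda_a\cdot Z),\qquad\eps^{-1}\int\varphi_a\zeta_a\omega\,ds\,d\theta=\gamma_a .$$
Let $\varphi'$ be the sum of the $\varphi_a$, cut off in $\ell_0\le r\le2\ell_0$. Then $\|(0,\varphi',\lambda)\|\lesssim\|(f,\gamma)\|$, and
$$f'=f+\sum\lambda_a\cdot Z-\varrho^{-2}\LL_c\varphi'$$
vanishes where $r\le\ell_0$. On each sheet, $\sigma f'$ extends by zero to a function on $\Sigma$. For the main sheets we obtain $F\colon\Sigma\to\R^d$, with $\|F\|_{C_\ell^{0,\alpha}}\lesssim\|(f,\gamma)\|$. For a leaf we call this function $F^*$. Define
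$$\Pi(f,\gamma)=\frac1d\sum_iF_i\ \text{ in Case A},\qquad\Pi=0\ \text{ in Case B}.$$

\step{Step 2: the sheets.} We find $\varphi''$, depending linearly on the data, such that $\psi=(0,\varphi'+\varphi'',\lambda)$ satisfies
\begin{equation}\label{step2}
\|\psi\|+\eps^{-1/4}\|\DD\psi-(f,\gamma)\|\lesssim\|(f,\gamma)\|+\eps^{-1}\|\LL_0^{-1}\Pi(f,\gamma)\|_\infty .
\end{equation}
Normalize the right-hand side to be $1$. On a leaf, Green's formula gives $\LL^{-1}F^*=O(\eps)$. Let $\iota_a$ be the value of this function at $p_a$ in Case B, and let $\iota_a=0$ in Case A. With $\tau=T'(\rho)$, solve
$$\AAA\bar\xi=F-\sum_a(\tau^{-1}\iota)_av_a\vartheta_a,\qquad\text{and set}\quad\dot\rho=\tau^{-1}\big(\langle\bar\xi\rangle+\iota\big).$$
The $V^\perp$-component of $\bar\xi$ is given by $\LL_0^{-1}\Pi(f,\gamma)$, and its $V$-component is estimated by Lemma \ref{L:springs}. Hence $\|\bar\xi\|_{C_\ell^{2,\alpha}}+|\dot\rho_a|\lesssim\eps$.

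Put $\xi=\bar\xi-\sum\dot\rho_av_aK_a$ on the main sheets and $\xi=\LL^{-1}F^*-\sum\dot\rho_aG^*(\cdot,p_a)$ on each leaf. Away from the poles, $\LL_0\xi=F$ and $\LL\xi=F^*$ respectively. The relation $\tau\dot\rho=\langle\bar\xi\rangle+\iota$ is the linearization of (\ref{T}). Thus, as in (\ref{expansion}), on the two sheets of the $a$-th neck
$$\xi^\pm=\dot c_a\pm\dot\rho_a\Big(\log\frac{2r}{\rho_a}-1\Big)+O(\ell r),\qquad\dot c_a=O(\eps).$$
Define $\varphi''=\sigma\xi$ where $\varrho\ge2r_1$, and $\varphi''=\dot c_a\tanh s+\dot\rho_a(s\tanh s-1)$ where $\varrho\le r_1$. In between we interpolate with a cut-off function. There the two expressions differ by $O(\ell r_1+\eps^3r_1^{-2})=O(\eps^{5/4})$ in $C^{2,\alpha}$. Now (\ref{step2}) follows from (\ref{models}). This settles Case B.

\step{Step 3: the common displacement.} In Case A we choose $w$ so as to control the last term in (\ref{step2}). For $\chi\in C^1(\Sigma)$ set
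$$\langle f,\chi\rangle=\int_Mf\,\chi\,\nu\cdot N\,dA,\qquad[\chi]=\int_\Sigma\sup_{B_\ell(x)}\big(|\chi|+|\nabla\chi|\big)\,dx .$$
We claim that
\begin{align}
\langle f,\chi\rangle&=d\int_\Sigma\Pi(f,\gamma)\chi+O(\ell)\|(f,\gamma)\|\,[\chi],\label{force}\\
\E''(X)[w\nu,\chi\nu]&=d\int_\Sigma\chi\,\LL w+O(\ell)\|w\|_{C^1}[\chi].\label{hessian}
\end{align}

To prove (\ref{force}), note that $\nu\cdot N\,dA=\sigma\jmath\,dA_\Sigma$ on the sheets, so that $f'$ gives the main term. On a neck we may replace $\chi\,\nu\cdot N\,dA$ by $\chi(p_a)\varrho^2\tanh s\,ds\,d\theta$ within the stated error. Then $f-f'$ gives no contribution, because $\LL_c\tanh s=0$ and $Z$ has zero mean in $\theta$.

To prove (\ref{hessian}), observe that $\E(X+w\nu)$ is the integral over $M$ of a smooth function of $x,z,N,w,\nabla w$. In its Hessian with respect to $(w,\nabla w)$ we replace $(z,N,dA)$ by $(0,\sigma_i\nu,dA_\Sigma)$. The error is $O(\eps/\varrho)$, and its integral over the part of $M$ lying above a disc of radius $\ell$ is $O(\ell^3)$. The cores, and the discs which they replace, have area $O(\eps^2)$. Since $\sum\sigma_i=td$, what remains is $d$ times the second variation at $\Sigma$ of the energy associated with $tH$. The claim is proved.

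Let $f_w$ be the first component of $\DD(w,0,0)$. Since $\|\FF(X)\|_0+|\lambda_a^0|\lesssim\ell$, the left-hand side of (\ref{hessian}) equals $\langle f_w,\chi\rangle$ up to the same error. For $\ell_1\in[\ell,1]$ consider the heat operator $\mathfrak S=e^{-\ell_1^2\LL_0}$ and set
$$\mathfrak Bw=\Pi\DD(w,0,0)-\LL w .$$
By the Gaussian bounds, the kernel $\chi_x$ of $\mathfrak S$ satisfies $[\chi_x]+\ell_1[\nabla_x\chi_x]\le C/\ell_1$. So (\ref{force}) and (\ref{hessian}) give
$$\|\mathfrak{SB}w\|_{C_\ell^{0,\alpha}}\lesssim(\ell/\ell_1)\|w\|_*,\qquad\text{uniformly in }\ell_1 .$$
We also have $\|\LL^{-1}h\|_*\lesssim\|h\|_{C_\ell^{0,\alpha}}$. This follows from the $W^{2,q}$ estimate with $q=\log n$, whose constant is at most $Cq$, and from the Schauder estimate on discs of radius $\ell$ after subtracting an affine function.

We can therefore fix $\ell_1\lesssim\ell$ such that $\LL^{-1}\mathfrak{SB}$ has norm at most $\frac12$, and solve
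$$\LL w=\mathfrak Sh,\qquad h:=\Pi(f,\gamma)-\mathfrak Bw ,$$
with $\|w\|_*+\|h\|_\infty\lesssim\|(f,\gamma)\|$. The new data $(\tilde f,\tilde\gamma)=(f,\gamma)-\DD(w,0,0)$ satisfy $\Pi(\tilde f,\tilde\gamma)=h-\mathfrak Sh$. Hence
$$\|\LL_0^{-1}\Pi(\tilde f,\tilde\gamma)\|_\infty=\Big\|\int_0^{\ell_1^2}e^{-s\LL_0}h\,ds\Big\|_\infty\lesssim\eps\|(f,\gamma)\| .$$
Applying Steps 1 and 2 to $(\tilde f,\tilde\gamma)$ completes the proof.
\qed

\section{The reduced problem}\label{S:reduced}

\begin{Theorem}\label{T:reduction}
For every $p\in\K$ there is $\psi_p=(w_p,\varphi_p,\lambda_p)$ with $\GG(\psi_p)=0$ and $\|\psi_p\|\lesssim\eps$. In the interior of $\K$ the immersions $\hat X_p=X_{\psi_p}$, suitably parametrized, depend smoothly on $p$.
\end{Theorem}

\Proof
Write $\GG(\psi)=\GG(0)+\DD\psi+\mathfrak N(\psi)$ and look for $\psi=\mathfrak Rh$. The equation becomes
$$h=-\GG(0)-\mathfrak N(\mathfrak Rh).$$
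By Lemmata \ref{L:error} and \ref{L:smooth} and Theorem \ref{T:linear}, the right-hand side is a contraction of the ball $\|h\|\le\eps^{3/4}$, and its fixed point is $O(\eps)$.

The dependence on $p$ is a qualitative matter, for fixed $n$. By Lemma \ref{L:local}, $X_p$ is smooth in $p$. The construction does not depend on the frames chosen at the points $p_a$. For nearby configurations we identify each sheet by a diffeomorphism of $\Sigma$ which matches the normal coordinates at its poles. We reparametrize the necks radially in the region $r<\ell_0/2$.

After these identifications the elliptic problems in Steps 1 and 2 above have coefficients which are smooth in $p$. Different sheets are coupled only through finite rank operators and through $\mathfrak S$, and these have smooth kernels. The only functions composed with $p$-dependent maps are $w$, which lies in the range of $\LL^{-1}\mathfrak S$, and $\xi$ in the region $r<\ell_0/2$, where its equation is homogeneous. Both are smooth, so no derivative is lost. Hence $\GG(\mathfrak Rh)$ is smooth in $(p,h)$, and the fixed point is smooth in $p$.
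\qed

\section{The variational argument}\label{S:variational}

We compare the reduced energy $\E(\hat X_p)$ with $2\pi W(p)$. The key result estimates the variation of their difference, rather than the difference itself.

\begin{Theorem}\label{T:energy}
If $p,p'\in\K$ differ in at most $k$ entries, then
$$\E(\hat X_{p'})-\E(\hat X_p)=2\pi\big(W(p')-W(p)\big)+O(k\eps^{9/4}).$$
\end{Theorem}

\Proof
We may assume $k\ge1$.

\step{Step 1: the estimate holds with $X_p$ in place of $\hat X_p$.} Cut every neck along the two circles $r=r_1=\eps^{3/4}$. The inner part of the catenoid has Euclidean area
\begin{equation}\label{catarea}
2\pi r_1^2+2\pi\rho_a^2\Big(\log\frac{2r_1}{\rho_a}-\frac12\Big)+O(\eps^4r_1^{-2}).
\end{equation}
The displacement $Y_a$ changes it by a boundary term $O(\eps\ell r_1)$ and a quadratic term $O(\ell^2r_1^2)$. The ambient metric and the field $\mathcal H$ contribute $O(\eps r_1^2)$. On the outer part, by (\ref{tail}), removing $\tilde u_a^\pm$ changes the energy by $O(\eps^{5/2})$. All these errors are $O(\eps^{9/4})$.

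On the outer part $\Sigma_i$ of a main sheet, the energy density of the graph of $u_i$ is
$$1-m_iu_i+\tfrac12\big(|\nabla u_i|^2+u_i^2\big)+\mathcal R,\qquad\mathcal R=O\big(\eps^2+\eps^3\varrho^{-2}+\eps^4\varrho^{-4}\big).$$
On a leaf there is no linear term, the quadratic term is the density of the form of $\LL$, and $\mathcal R=O(\eps^3\varrho^{-2}+\eps^4\varrho^{-4})$. The integral of $|\mathcal R|$ over a leaf, or over a disc of radius $\ell$ in a main sheet, is $O(\eps^{5/2})$. Integration by parts gives
$$\int_{\Sigma_i}\Big[\tfrac12\big(|\nabla u_i|^2+u_i^2\big)-m_iu_i\Big]=-\frac12\int_{\Sigma_i}m_iu_i-\frac12\sum\oint_{r=r_1}u_i\,\partial_ru_i ,$$
and similarly on the leaves. By (\ref{expansion}), the two boundary terms of the $a$-th neck add up to $-2\pi\rho_a^2\log(2r_1/\rho_a)+O(\eps\ell r_1)$. This cancels the logarithm in (\ref{catarea}). Therefore
$$\E(X_p)=\text{const}-\frac12\int_\Sigma m\cdot u-\pi\sum_a\rho_a^2+\sum_a\mathcal R_a+\sum_{\text{sheets}}\int\mathcal R,\qquad\mathcal R_a=O(\eps^{9/4}),$$
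where the constant does not depend on $p$, and $\mathcal R_a$ collects the errors made on the $a$-th neck. Now $\int m\cdot u=\int m\cdot u^0-2\pi\sum\rho_av_a\cdot u^0(p_a)$, while the identity $\sum\rho_a\partial_{\rho_a}W=0$ reads $2W=\sum\rho_av_a\cdot u^0(p_a)-\sum\rho_a^2$. Hence
$$\E(X_p)=\text{const}+2\pi W(p)+\sum_a\mathcal R_a+\sum_{\text{sheets}}\int\mathcal R .$$

The remainders are local. For fixed $(p_a,e_a)$, the $a$-th neck and $\mathcal R_a$ are given by explicit formulas in $\rho_a$ and in the regular parts of $u_a^\pm$ on $B_{4\ell_0}(p_a)$. These formulas have Lipschitz constants at most $\eps^{-20}$ with respect to the $C^4$ norm. The density $\mathcal R$ is a smooth function of the point, the height and its gradient.

Let $\mathcal U$ be given by Lemma \ref{L:local}. The necks whose discs meet $\mathcal U$, their leaves, and the parts of the main sheets above $\mathcal U$ contribute $O(k\eps^{9/4})$ to the remainders, both for $p$ and for $p'$. The other contributions for $p$ and $p'$ differ by $O(\eps^{50})$ in total. This proves Step 1.

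In Case A the same argument applies to $f_p$, since the integral of $|f_p|$ above a disc of radius $\ell$ is $O(\eps^2)$. It gives
\begin{equation}\label{fdiff}
|\langle f_p,\chi\rangle-\langle f_{p'},\chi\rangle|\lesssim k\eps^2\|\chi\|_{C^1},
\end{equation}
where each pairing is computed on its own surface.

\step{Step 2: the effect of the correction.} Consider the Lagrangian
$$\Lambda(\psi)=\E(X_\psi)-\eps^2\sum_a(\lambda_a^0+\lambda_a)\cdot\C_a(X_\psi).$$
Then $\Lambda'(\psi_p)=0$ and $\Lambda(\psi_p)=\E(\hat X_p)$. The third derivative of $\Lambda$ is $O(1)$ for $\|\psi\|\le\ell$. For the constraints this follows from Lemma \ref{L:smooth}. For $\E$ it follows from $\int(|Y|+|\nabla Y|)^3dA\lesssim\|\psi\|^3$, where $Y=X_\psi-X$; in Case B one uses here $|Y|+|\nabla Y|\lesssim\eps\varrho^{-1}\|\psi\|$. Thus
$$\Lambda(\psi_p)=\Lambda(0)+\tfrac12\Lambda'(0)[\psi_p]+O(\eps^3).$$
By Lemma \ref{L:error}, $\Lambda(0)=\E(X_p)+O(\eps^2\ell)$. Since $\int_M\varrho^{-2}dA\lesssim n$, we also have
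$$\Lambda'(0)[\psi_p]=\langle f_p,w_p\rangle+\int f_p\varphi_p\,dA-\eps^2\sum_a\lambda_{p,a}\cdot\C_a(X_p)=\langle f_p,w_p\rangle+O(\eps^3).$$
Therefore $\E(\hat X_p)=\E(X_p)+\frac12\langle f_p,w_p\rangle+O(\eps^{5/2})$. In Case B the proof is complete.

\step{Step 3: the term $\langle f_p,w_p\rangle$ in Case A.} Expand the equation $\Lambda'(\psi_p)[(\chi,0,0)]=0$ about $\psi=0$. The constraints contribute an operator of norm $O(\eps)$ to $\Lambda''(0)$. Moreover
$$|\E''(X)[\varphi N,\chi\nu]|\lesssim\|\varphi\|_2\|\chi\|_*\int_M\frac\eps\varrho\,dA\lesssim\ell\|\varphi\|_2\|\chi\|_* .$$
With (\ref{hessian}) we obtain
$$\langle f_p,\chi\rangle=-d\int_\Sigma\chi\,\LL w_p+O(\eps\ell)\|\chi\|_* .$$
The same holds for $p'$. Since $\LL$ is symmetric, $\langle f_p,w_{p'}\rangle-\langle f_{p'},w_p\rangle=O(\eps^{5/2})$. Using (\ref{fdiff}) we conclude that
$$\langle f_p,w_p\rangle-\langle f_{p'},w_{p'}\rangle=\langle f_p,w_p+w_{p'}\rangle-\langle f_{p'},w_p+w_{p'}\rangle+O(\eps^{5/2})=O(k\eps^{5/2}).\quad\square$$

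\medskip
\noindent\emph{Proof of Theorem \ref{T:gluing}.}

\step{Step 1: the reduced energy has an interior maximum.} The set $\K'=\{D\le\eps^2/2\}$ is compact, nonempty and contained in the interior of $\K$. Starting from $p\in\K\setminus\K'$, perform moves which increase $W$ by more than $\eps^2/2$ as long as this is possible. Since $W$ is bounded, after some number $k\ge1$ of moves we reach $p'\in\K'$. The intermediate configurations need not lie in $\K$. By Theorem \ref{T:energy}, for large $n$,
$$\E(\hat X_{p'})-\E(\hat X_p)\ge k\big(\pi\eps^2-O(\eps^{9/4})\big)>0 .$$
Thus a maximum point $p$ of the reduced energy on $\K'$ is a maximum point on $\K$, and hence a critical point.

\step{Step 2: the multipliers vanish.} At this point $\FF(\hat X_p)=\sum\hat\lambda_b\cdot Z_b$, where $\hat\lambda=\lambda^0+\lambda_p$. Move one point $p_a$ with unit velocity $\xi$, transporting its frame in a parallel way, and let $Y$ be the corresponding variation of $\hat X_p$. All the constraints remain zero along this variation.

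For $b\ne a$ the functional $\C_b$ does not depend on $p_a$, so $\int Z_b\,Y\cdot\hat N\,d\hat A=0$. The functional $\C_a$ is carried along by the motion of the coordinates $(y,z)$, whose velocity field is $\Xi=\xi+O(\eps)$ on the core. Hence
$$\int Z_a\,Y\cdot\hat N\,d\hat A=\int Z_a\,\Xi\cdot\hat N\,d\hat A=-\pi\eps\Big(\int\zeta_a\sech s\,ds\Big)\xi+O(\eps\ell).$$
By criticality $\hat\lambda_a$ is orthogonal to this vector for every $\xi$. So $\hat\lambda_a=0$ for all $a$, and $\hat X_p$ has mean curvature $H$. By elliptic regularity it is smooth after a reparametrization.

\step{Step 3: the surfaces are simple.} Choose $x\in\Sigma$ outside all the discs $B_{4\ell_0}(p_a)$. The normal segment through $x$ meets each sheet exactly once, transversally and with sign $\sigma$. Suppose that $\hat X_p$ factors through a covering. The normal descends to the quotient, because $H>0$. So the degree of the covering divides both the number of upper sheets and the number of lower sheets. These numbers are coprime, and the degree is one.

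The genus is given by (\ref{genus}), and $n$ is any large integer. The assertions on convergence and on areas follow from the construction and from $\|\psi_p\|\lesssim\eps$.
\qed

\section{The barrier condition}\label{S:barriers}

\noindent\emph{Proof of Theorem \ref{T:all}.}
By the theorem of Bakelman--Kantor and Treibergs--Wei \cite{BK,TW}, conditions $(H_3)$ and $(H_4)$ imply that the annulus contains a radial graph $\Sigma$ over the unit sphere with mean curvature $H$. By $(H_3)$ it does not touch the boundary. Differentiating $\FF$ along the dilations of $\Sigma$, we find
$$\LL(x\cdot\nu)=-2(H+x\cdot\nabla H)>0 .$$
Since $x\cdot\nu>0$, the first eigenvalue of $\LL$ is positive. Theorem \ref{T:gluing}(B) applies.
\qed

From now on $H$ is as in Theorem \ref{T:main}. We use the standard theory of sets of finite perimeter \cite{Mag}, and in particular the smoothness in $\R^3$ of the boundaries of local minimizers of
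$$\mathcal F_t(E)=\Per(E)-2t\int_EH .$$
For a bounded open set $\Omega$, possibly empty, let $\mathsf m(t,\Omega)$ be the infimum of $\mathcal F_t$ over the sets of finite volume containing $\Omega$. A minimizer is \emph{free} if it contains a neighborhood of $\overline\Omega$. Its boundary is then smooth and stable, with mean curvature $tH$. We say that $\Omega$ is a \emph{$t$-barrier} if every $x\in\partial\Omega$ lies on the boundary of an open subset of $\Omega$ which is smooth near $x$ and has mean curvature less than $tH(x)$ at $x$.

\begin{Lemma}\label{L:obstacle}
There is $t_1>1$ such that the following holds for $t\in(0,t_1]$.
\begin{itemize}
\item[(a)] Minimizers exist. They lie in a ball which depends only on $H$ and on a ball containing $\Omega$.
\item[(b)] There is an absolute constant $c_1>0$ such that a minimizer $E$ with $|B_r(x)\setminus E|\le c_1r^3$ contains $B_{r/2}(x)$.
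\item[(c)] If $\Omega$ is a $t$-barrier, then every minimizer is free.
\end{itemize}
\end{Lemma}

\Proof
(a) There are $R$ and $\kappa<1$ such that $2\int_FH\le\kappa\Per(F)$ for every $F\subset\R^3\setminus B_R$ of finite volume. Under $(H_1)$ this follows from the H\"older and isoperimetric inequalities. Under $(H_2)$ it follows from $\dv(x/|x|)=2/|x|$. Fix $t_1\in(1,1/\kappa)$ and enlarge $R$ so that $\Omega\subset B_R$.

The sets $E$ with $\mathcal F_t(E)\le\Per(B_R)$ have uniformly bounded perimeter and volume. With $v(r)=|E\setminus B_r|$, for almost every $r>R$ we have
$$\mathcal F_t(E)-\mathcal F_t(E\cap B_r)\ge(1-t_1\kappa)\Per(E\setminus B_r)+2v'(r)\ge c\,v(r)^{2/3}+2v'(r).$$
As long as $v>0$ and truncation does not lower the energy, $v^{1/3}$ decreases at a definite rate. So there is a fixed $R'$ such that either $E\subset B_{R'}$, or a truncation at some radius in $(R,R')$ lowers the energy. The direct method now gives (a).

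(b) Since $H>0$, we have $\Per(E)\le\Per(E\cup B_s(x))$ for all $s$. With the isoperimetric inequality this gives $v^{2/3}\le Cv'$ for $v(s)=|B_s(x)\setminus E|$. Integration yields (b).

(c) Near $x\in\partial\Omega$, write the given subset of $\Omega$ as $\{x_3<f(x')\}$, with $x$ at the origin. Consider the lens
$$F=\{f(x')\le x_3<f(x')+\delta(\delta^2-|x'|^2)\}.$$
For small $\delta$, the upward unit normal $\Xi$ to the vertical translates of its upper face satisfies $\dv\Xi<2tH$ on $F$. By the divergence theorem, $\Per(E\cup F)-\Per(E)\le\int_{F\setminus E}\dv\Xi$. Minimality forces $|F\setminus E|=0$. Hence $E$ contains a neighborhood of $x$.
\qed

If Almgren's inequality holds, then $\mathsf m(t,\emptyset)<0$ for some $t<1$. A minimizer is nonempty and has mean curvature $tH<H$, so (i) is satisfied.

\begin{Lemma}\label{L:stable}
If (i) holds, there are a rational $t\in(\frac13,1)$ and a nondegenerate surface with mean curvature $tH$.
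\end{Lemma}

\Proof
The set $\Omega$ in (i) is a $t$-barrier for all $t$ in some interval $(t_0,1)\subset(\frac13,1)$. The function $\mathsf m(t)=\mathsf m(t,\Omega)$ is concave, so it has a second order expansion at some $t\in(t_0,1)$. Let $E$ be a minimizer for this $t$. It is free, and $\mathsf m'(t)=-2\int_EH$.

Let $\Sigma$ be a component of $\partial E$, and suppose that the first eigenvalue of $\LL$ is zero, with eigenfunction $\varphi>0$. Displacing $\Sigma$ by $\tau\varphi\nu$ we obtain a competitor for $\mathcal F_{t+s}$. Hence, for small $s,\tau>0$,
$$-Cs^2\le\mathsf m(t+s)-\mathsf m(t)-\mathsf m'(t)s\le-2s\tau\int_\Sigma H\varphi+C(\tau^3+s\tau^2).$$
Taking $\tau$ equal to a large multiple of $s$ and letting $s\to0$, we reach a contradiction. Thus the first eigenvalue is positive. By the implicit function theorem, $\Sigma$ persists as a nondegenerate surface for all nearby values of $t$.
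\qed

\begin{Lemma}\label{L:necessity}
Statement (ii) implies statement (i).
\end{Lemma}

\Proof
Let $X\colon M\to\R^3$ be a simple, non-embedded $H$-surface. Let $\Theta$ be the complement of the unbounded component of $\R^3\setminus X(M)$, and let $\Theta_\delta$ be its open $\delta$-neighborhood. Every point of $\partial\Theta_\delta$ lies on a parallel surface of a piece of $X$, which locally bounds a subset of $\Theta_\delta$. Hence, for small $\delta$, the set $\Theta_\delta$ is a $t$-barrier whenever $t\ge1+C\delta$.

\step{Step 1.} \emph{There is a small $\delta_0>0$ such that, if $|t-1|\le\delta_0$ and $0<\delta\le\delta_0$, every free minimizer for $\mathsf m(t,\Theta_\delta)$ contains $\Theta_{3\delta_0}$.}

Otherwise there are free minimizers $E_j\supset\Theta$, lying in a fixed ball, with $t_j\to1$ and $\dist(\partial E_j,\Theta)\to0$. The curvatures of $\partial E_j$ are uniformly bounded. Indeed, if they were not, a blow-up at the points of maximal curvature would give a complete, two-sided, stable minimal surface in $\R^3$ which is not a plane. No such surface exists \cite{FS}.

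Next, two adjacent local sheets of $\partial E_j$ cannot approach each other. If the region between them lies outside $E_j$, this is excluded by Lemma \ref{L:obstacle}(b). If it lies inside, we get in the limit two tangent graphs $f_1\le f_2$ with $\Delta(f_2-f_1)=-4H<0$ at the contact point, which is impossible.

So a subsequence converges smoothly to a smooth open set $E$, whose boundary has mean curvature $H$, with $\Theta\subset\overline E$ and $\Theta\cap\partial E\ne\emptyset$. The contact points belong to $\partial\Theta\subset X(M)$. A sheet of $X$ through such a point touches $\partial E$ from inside. As $H>0$, its normal is the outer normal of $E$. By the strong maximum principle the sheet lies in $\partial E$ near that point. Thus $X^{-1}(\partial E)$ is open, closed and nonempty, and $X$ covers a component of $\partial E$. Being simple, $X$ is an embedding, a contradiction.

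\step{Step 2.} For $t\in(1,1+\delta_0]$ and all sufficiently small $\delta$, the minimizers for $\mathsf m(t,\Theta_\delta)$ are free, so they contain $\Theta_{3\delta_0}$. Hence $\mathsf m(t,\Theta_{\delta_0/2})=\mathsf m(t,\Theta_{\delta_0})$. By continuity this also holds for $t=1$. Therefore every minimizer for $\mathsf m(1,\Theta_{\delta_0})$ is a free minimizer for $\mathsf m(1,\Theta_{\delta_0/2})$, and it contains $\Theta_{3\delta_0}$ by Step 1.

As $t\uparrow1$, the minimizers for $\mathsf m(t,\Theta_{\delta_0})$ converge in $L^1$, along a subsequence, to such a set. By Lemma \ref{L:obstacle}(b) they eventually contain $\Theta_{2\delta_0}$. So they are free, and their boundaries have mean curvature $tH<H$.
\qed

\noindent\emph{Proof of Theorem \ref{T:main}.}
Assume (i), and take $t$ and $\Sigma$ from Lemma \ref{L:stable}. Write $t=\frac{P-Q}{P+Q}$ with $P,Q$ coprime. Since $t>\frac13$, we have $P-Q\ge2$. Theorem \ref{T:gluing}(A) gives simple $H$-surfaces of every large genus. Their winding number about a fixed point enclosed by $\Sigma$ is $P-Q$, so they are not embedded. This proves (iii). Clearly (iii) implies (ii), and (ii) implies (i) by Lemma \ref{L:necessity}.

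Finally, assume that $(H_2)$ holds and that (i) fails. We show that simple $H$-surfaces have bounded genus. By Lemma \ref{L:necessity} such a surface is the boundary of a smooth bounded set $E$. It is stable, since otherwise a small outward displacement along the first eigenfunction would give (i). At its point farthest from the origin one has $|x|H(x)\ge1$, so it lies in a fixed ball. Its area equals
$$\int_{\partial E}H\,x\cdot\nu=\int_E\dv(Hx),$$
and is therefore bounded. The stability inequality with the test function $1$ then bounds $\int|A|^2$, and the Gauss--Bonnet theorem bounds the genus.
\qed

\begin{thebibliography}{99}
\footnotesize
\bibitem{Al} A.D. Alexandrov, Uniqueness theorems for surfaces in the large V, \emph{Vestnik Leningrad Univ.} 13 (1958).
\bibitem{BK} I.Ya. Bakelman, B.E. Kantor, Existence of a hypersurface homeomorphic to the sphere in Euclidean space with a given mean curvature, \emph{Geometry and Topology} 1, Leningrad (1974).
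\bibitem{BP} A. Butscher, F. Pacard, Doubling constant mean curvature tori in the 3-sphere, arXiv:math/0511742.
\bibitem{CIM} P. Caldiroli, A. Iacopetti, M. Musso, On the non-existence of compact surfaces of genus one with prescribed, almost constant mean curvature, close to the singular limit, arXiv:2008.13531.
\bibitem{CMa} P. Caldiroli, R. Musina, Existence of minimal $H$-bubbles, \emph{Commun. Contemp. Math.} 4 (2002).
\bibitem{CM} P. Caldiroli, M. Musso, Embedded tori with prescribed mean curvature, arXiv:1709.08495.
\bibitem{CZ} D.R. Cheng, X. Zhou, Existence of constant mean curvature 2-spheres in Riemannian 3-spheres, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{CS} A.C.-P. Chu, D. Stern, Minimal surface doublings and electrostatics for Schr\"odinger operators, arXiv:2509.18630.
\bibitem{FS} D. Fischer-Colbrie, R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature, \emph{Comm. Pure Appl. Math.} 33 (1980).
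\bibitem{GL} F. Gaia, X. Li, Existence of constant mean curvature surfaces with controlled topology in 3-manifolds, arXiv:2602.16635.
\bibitem{K1} N. Kapouleas, Compact constant mean curvature surfaces in Euclidean three-space, \emph{J. Differential Geom.} 33 (1991).
\bibitem{K2} N. Kapouleas, Constant mean curvature surfaces constructed by fusing Wente tori, \emph{Invent. Math.} 119 (1995).
\bibitem{KM} N. Kapouleas, P. McGrath, Generalizing the linearized doubling approach, I, \emph{Camb. J. Math.} 11 (2023).
\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem{Maz} L. Mazurowski, Prescribed mean curvature min-max theory in some non-compact manifolds, \emph{Adv. Math.} (2025).
\bibitem{Ri} M. Ritor\'e, Examples of constant mean curvature surfaces obtained from harmonic maps to the two sphere, \emph{Math. Z.} 226 (1997).
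\bibitem{RS} S. Rota Nodari, S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems, \emph{Int. Math. Res. Not.} (2015).
\bibitem{SS} L. Sarnataro, D. Stryker, Optimal regularity for minimizers of the prescribed mean curvature functional over isotopies, preprint (2023).
\bibitem{TW} A.E. Treibergs, S.W. Wei, Embedded hyperspheres with prescribed mean curvature, \emph{J. Differential Geom.} 18 (1983), 513--521.
\bibitem{WY} J. Wei, S. Yan, Infinitely many positive solutions for the nonlinear Schr\"odinger equations in $\R^N$, \emph{Calc. Var. Partial Differential Equations} 37 (2010).
\bibitem{We} H.C. Wente, Counterexample to a conjecture of H. Hopf, \emph{Pacific J. Math.} 121 (1986).
\bibitem{Wi} D. Wiygul, Minimal surfaces in the 3-sphere by stacking Clifford tori, \emph{J. Differential Geom.} 114 (2020).
\bibitem{Yau} S.T. Yau, Problem section, in \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. 102, Princeton, 1982.
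\bibitem{ZZ} X. Zhou, J.J. Zhu, Existence of hypersurfaces with prescribed mean curvature I: generic min-max, \emph{Camb. J. Math.} 8 (2020).
\end{thebibliography}

\end{document}
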